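\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\I}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\qi}{q^{\rm in}}
\newcommand{\qo}{q^{\rm out}}

\begin{document}

\title[Non-uniqueness in $L^2$]{Non-uniqueness for the 2D cubic nonlinear Schr\"odinger equation with $L^2$ data on rational and irrational tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic nonlinear Schr\"odinger equation on the 2D torus is ill-posed in the critical space $L^2$. For a dense set of data, two smooth approximations of the same datum produce solutions with different limits. This holds on every rational torus and on a residual set of irrational ones.
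\end{abstract}

\maketitle

\section{Introduction}

Our aim is to decide the endpoint case $s=0$ of the Cauchy problem for the cubic nonlinear Schr\"odinger equation (NLS) in $H^s(\T^2)$. We call a rectangular torus \emph{rational} when the ratio of its periods is rational, and \emph{irrational} otherwise. Bourgain \cite{B93} proved local well-posedness for $s>0$ on rational tori, and the decoupling theorem of Bourgain and Demeter \cite{BD} removed the rationality assumption. For $s<0$ there is norm inflation, see \cite{K19}. The remaining value $s=0$ is scaling critical, and it is the level of the conserved mass. On $\R^2$ and on $\R\times\T$, small $L^2$ data have a Lipschitz flow \cite{CW,TT}. On $\T^2$ the $L^4$ Strichartz estimate loses a logarithm, which prevents a Picard iteration in $L^2$ \cite{TT,K14}. Herr and Kwak found the exact size of this loss \cite{HK1}; see \cite{WX} for irrational tori. They went on to prove global well-posedness for all $s>0$, and to show that the solution map is not uniformly continuous in $L^2$ \cite{HK2}. Many well-posed equations fail to have a uniformly continuous flow, so these results leave room for a continuous flow on $L^2(\T^2)$. To our knowledge, its existence has been open since \cite{B93}.

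This question is the deterministic counterpart of the theory with random data. Bourgain \cite{B96} showed that the truncated Wick ordered NLS converges for almost every datum drawn from the Gibbs measure, which lives just below $L^2$. Fan, Ou, Staffilani and Wang \cite{FOSW} extended this to irrational tori, and Deng, Nahmod and Yue \cite{DNY} to higher powers. We show that a theory covering all data and all approximations is impossible already in $L^2$, even for small mass.

The proof turns the logarithmic loss into an instability. A packet of mass $\mu$ that fills a box of $N^2$ frequencies evolves at the rate $\mu\log N$, according to the continuous resonant equation of Faou, Germain and Hani \cite{FGH}. That equation has explicit stationary waves \cite{GHT}, some of which are linearly unstable \cite{GGT}. Thus arbitrarily fast instabilities are available at an arbitrarily small cost in mass. We connect infinitely many of them in a chain, so that a perturbation at infinite frequency reaches a fixed mode in finite time. Frequencies are placed in generic position, in the spirit of \cite{CKSTT}. The use of a chain of ever faster modes to obtain two solutions from one critical datum is reminiscent of the work of Coiculescu and Palasek \cite{CP} on the Navier--Stokes equations.

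\subsection{Statement of main result}
Let $\T^2=(\R/2\pi\Z)^2$ carry the normalized measure. For $\gamma>0$ put $\Delta_\gamma=\partial_1^2+\gamma\partial_2^2$ and $\langle p,q\rangle_\gamma=p_1q_1+\gamma p_2q_2$. Rational tori correspond to $\sqrt\gamma\in\Q$. We study
\begin{equation}\label{nls}
i\partial_tu+\Delta_\gamma u=\pm|u|^2u .
\end{equation}

\begin{thm}\label{main}
There is a residual set $\mathcal G\subset(0,\infty)$, containing every $\gamma$ with $\sqrt\gamma\in\Q$, such that for $\gamma\in\mathcal G$ and either sign in \eqref{nls} the following holds for a dense set of $u_0\in L^2(\T^2)$. There are $T>0$ and two sequences of trigonometric polynomials, both converging to $u_0$ in $L^2$, whose solutions exist on $[0,T]$ and converge in $C([0,T];L^2)$ to limits $u$ and $\tilde u$ with
\[
|\widehat u(t_j,q_j)|\neq|\widehat{\tilde u}(t_j,q_j)|
\]
for some times $t_j\downarrow0$ and some frequencies $q_j\in\Z^2$.
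\end{thm}

\begin{cor}
Let $\gamma\in\mathcal G$. For no $T>0$ and no open ball $B\subset L^2(\T^2)$ does the solution map, defined on smooth data, extend to a continuous map from $B$ to $C([0,T];\mathcal D'(\T^2))$.
\end{cor}

\begin{rem}
The moduli of the Fourier coefficients differ, so Wick ordering or any other change of phase cannot repair the failure. We do not claim that $\mathcal G$ has positive measure, and we leave open whether the theorem holds on every irrational torus.
\end{rem}

\subsection{The forced equation and main propositions}
We treat the sign $+$; for the other sign see Remark \ref{sign}. Write $u=e^{-2it\|u_0\|_2^2}\sum_pf(t,p)e^{ip\cdot x-it\langle p,p\rangle_\gamma}$. Then \eqref{nls} becomes the Wick ordered equation $\dot f=-i\mathcal N_\gamma(t,f)$, where
\[
\mathcal N_\gamma(t,f)(p)=\sum_{\substack{p_1-p_2+p_3=p\\ p_2\ne p_1,p_3}}e^{it\Omega}f(p_1)\overline{f(p_2)}f(p_3)-|f(p)|^2f(p),\qquad\Omega=2\langle p_1-p_2,p_3-p_2\rangle_\gamma .
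\]
Our induction runs on the equation forced at a single mode $p$,
\begin{equation}\label{forced}
\dot f=-i\mathcal N_\gamma(t,f)+F(t)\delta_p .
\end{equation}
At each step we attach two model systems to this mode.

The first is the \emph{amplifier}. Let $\I=\Z\sqcup\{1^*,\dots,n^*\}$, where the starred indices stand for rows and columns at infinity. The points $(i^*,j^*)\in\I^2$ are called \emph{corners}. A \emph{rectangle} $(q_1,q_2,q_3,q)$ in $\I^2$ is either a Euclidean rectangle in $\Z^2$, listed in cyclic order, or a quadruple with $q=(x,y)$, $q_2=(x',y')$ and $\{q_1,q_3\}=\{(x,y'),(x',y)\}$. The amplifier equation for $U:\I^2\to\mathbb C$ is
\begin{equation}\label{amp}
\dot U=-i\mathcal M(U),\qquad\mathcal M(U)(q)=\sum_{\substack{\text{rectangles}\\ q_2\ne q_1,q_3}}U(q_1)\overline{U(q_2)}U(q_3)-|U(q)|^2U(q).
\end{equation}
Given a large parameter $\lambda$, define $N$ by $\lambda=6\log N$. Put $\langle q\rangle^2=1+|q|^2/N^2$, where starred coordinates count as $0$, and $\|U\|_{h^s}=\|\langle q\rangle^sU\|_{\ell^2}$. Fix $A=1000$.

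\begin{prop}\label{Pamp}
For every large $\lambda$ there are $n\lesssim1$, distinct corners $\qi,\qo$, and positive numbers $\kappa\lesssim\lambda^{1/2}$ and $D\le A\lambda^{-1/2}\log\lambda$ with $e^{\kappa D}\ge\lambda^{300}$, such that the following holds. For every $t_*\in[D,2A\lambda^{-1/2}\log\lambda]$ there is a solution $U$ of \eqref{amp} on $[0,t_*]$ that vanishes at $\qi$ and $\qo$, has finitely supported datum, and satisfies $\|U(t)\|_{h^1}\lesssim\lambda^{-1/4}$. The propagator $\Phi(t,s)$ of the equation linearized at $U$ has two properties.
\begin{enumerate}
\item It preserves a closed complex subspace of $\ell^2$ containing $\delta_{\qi}$ and $\delta_{\qo}$, on which $\|\Phi(t,s)\|\le\lambda e^{\kappa(t-s)}$ for $s\le t$.
\item The real-linear map $\mathsf Rz=\big(\Phi(t_*,t_*-D)(z\delta_{\qi})\big)(\qo)$ on $\mathbb C$ has norm at least $\lambda^{-5}e^{\kappa D}$.
\end{enumerate}
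\end{prop}

We lose control of an amplifier after time $t_*$, so we must be able to disconnect it. This is the role of the \emph{gate}. It consists of finitely many pairs $(a_j,b_j)$, with integers $n_j$, that solve
\begin{equation}\label{gate}
\begin{aligned}
i\dot a_j&=2(\Gamma+Z)e^{-2in_jt}b_j-(|a_j|^2+2|b_j|^2)a_j,\\
i\dot b_j&=2\overline{(\Gamma+Z)}e^{2in_jt}a_j-(2|a_j|^2+|b_j|^2)b_j,
\end{aligned}
\qquad\Gamma=\sum_je^{2in_jt}a_j\overline{b_j}.
\end{equation}
Its mass $\sum_j(|a_j|^2+|b_j|^2)$ is conserved.

\begin{prop}\label{Pgate}
Let $m>0$ be small, $\|g\|_{C^1[0,1]}\le m$ and $\varepsilon>0$. There is a gate, with initial data of mass $O(m)$, such that for every bounded function $Z$,
\[
|\Gamma(t)-g(t)|\le\varepsilon+Cm\int_0^t|Z|,\qquad0\le t\le1 .
\]
\end{prop}

The \emph{coupled system} lives on the disjoint union $\mathcal X$ of $\Z^2$, $\I^2$ and the indices of the gate. With $v=f(p)$ and $w=U(\qo)$, it consists of \eqref{gate} with $Z=v\bar w$ together with
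\begin{equation}\label{coupled}
\dot f=-i\mathcal N_\gamma(t,f)-2i\Gamma w\,\delta_p,\qquad\dot U=-i\mathcal M(U)-2i\overline\Gamma v\,\delta_{\qo}+F\delta_{\qi}.
\end{equation}
It can be realized inside the NLS. For $\iota:\mathcal X\to\Z^2$, let $\iota_*\mathbf f(k)=\sum_{\iota(x)=k}\mathbf f(x)$.

\begin{prop}\label{Pglue}
Let $\sqrt\gamma\in\Q$. There are maps $\iota_L:\mathcal X\to\Z^2$, equal to the identity on $\Z^2$ and injective on any given finite set for large $L$, with the following property. Let $\mathbf f$ range over a set of solutions of the coupled system that is compact in $C([0,T];\ell^1(\mathcal X))$. For large $L$, the solution of \eqref{forced} with datum $\iota_{L*}\mathbf f(0)$ and the same forcing $F$, placed at $\iota_L(\qi)$, exists on $[0,T]$. Its distance to $\iota_{L*}\mathbf f$ in $C([0,T];\ell^1)$ tends to $0$ as $L\to\infty$, uniformly in $\mathbf f$.
\end{prop}

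\section{Proof of Theorem \ref{main}: reduction and structure of the proof}

In this section we deduce the theorem from the three propositions. Sections \ref{prelim} and \ref{count} prepare the proof of Proposition \ref{Pamp}, which is given in Section \ref{secamp}. The other two propositions are proved in Section \ref{secglue}.

All our systems are locally Lipschitz ODEs in $\ell^1$, and their integral forms involve $F$ only through $\int_0^tF$. Hence existence on $[0,T]$ is an open condition, and the solution depends continuously on the datum, on $\gamma$, and on $F$ in the weak-$*$ topology of a bounded set. Trigonometric polynomials stay smooth as long as the $\ell^1$ norm is bounded.

\subsection{Notation}
Let $\lambda_k=16^k$, and let $\kappa_k,D_k$ be given by Proposition \ref{Pamp}. Put
\[
t_k=\sum_{j\ge k}D_j\le2A\lambda_k^{-1/2}\log\lambda_k,\qquad e_k(t)=e^{\kappa_k(t-t_{k+1})}.
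\]
Let $U_k,\Phi_k,\mathsf R_k$ be given by the same proposition with $t_*=t_k$. Thus amplifier $k$ receives its input at time $t_{k+1}$ and delivers its output at time $t_k$. Note that $D_k\gtrsim\lambda_k^{-1/2}$.

Choose $\nu_k\in\mathbb C$ with $|\nu_k|=1$ and $|\mathsf R_k\nu_k|=\|\mathsf R_k\|$. Choose $\beta_k\ge0$ supported in $[t_{k+1}-\lambda_k^{-50},t_{k+1}]$, with integral $1$ and $\|\beta_k\|_{C^1}\lesssim\lambda_k^{100}$. For a large constant $B$ define
\[
\theta_k=\lambda_k^{-B},\qquad F_k=\theta_k\nu_k\beta_k,\qquad c_k=\theta_k\mathsf R_k\nu_k .
\]
Then
\begin{equation}\label{ck}
|c_k|\ge\lambda_k^{-5}\theta_ke_k(t_k)\ge\lambda_k^{295}\theta_k .
\end{equation}

By Lemma \ref{tri} below, the linearized operator at $U_k$ has norm $O(\lambda_k^{1/2})$ on $\ell^2$ and on $h^1$. So there is $C_1$, independent of $B$, such that $e_k^{\pm1}$ and $\|\Phi_k\|_{h^1\to h^1}$ are at most $\lambda_k^{C_1}$ on $[0,t_k]$. Suppose that $U$ solves \eqref{amp} with datum $U_k(0)+\xi_0$ and an additional forcing $H$, where $\|\xi_0\|_{h^1}+\|H\|_{L^1h^1}\le\lambda_k^{2C_1}\theta_k$. Gronwall's inequality bounds the error of the linear approximation by $\lambda_k^{C_2}\theta_k^2$, with $C_2$ independent of $B$. We fix $B=C_2+3C_1+200$, and obtain for $t\le t_k$
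\begin{equation}\label{linapp}
\Big\|U(t)-U_k(t)-\Phi_k(t,0)\xi_0-\int_0^t\Phi_k(t,s)H(s)\,ds\Big\|_{h^1}\le\lambda_k^{-100}\theta_ke_k(t).
\end{equation}
From now on constants may depend on $B$.

\subsection{The induction}
Fix a finitely supported function on $\Z^2$. Choose $T\le1$ so that \eqref{forced}, with this datum, is solvable in $\ell^1$ on $[0,T]$ for all $\gamma$ and all $|F|\le1$. Take $k_0$ large, so that in particular $t_{k_0}<T$. Call the datum $f_{k_0}$, and set $p_{k_0}=0$.

A forcing $F$ is \emph{$k$-admissible} if $|F|\le2^{-k}$. It \emph{carries} $\alpha\in\{0,1\}$ at level $k$ if, in addition, for some $\alpha'\in\mathbb C$,
\begin{equation}\label{carry}
|\alpha'-\alpha|\le\tfrac18+2^{-k},\qquad\int_0^{t_k}\frac{|F-\alpha'F_k|}{e_k}\,dt\le\lambda_k^{-20}\theta_k .
\end{equation}
Both classes of forcings are weak-$*$ compact. We construct finitely supported data $f_k$ and modes $p_k,q_k$ with the following property.

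\medskip\noindent$(H_k)$ \emph{For every $k$-admissible $F$, the solution $f$ of \eqref{forced} with datum $f_k$ and $p=p_k$ exists in $\ell^1$ on $[0,T]$. If $k>k_0$ and $F$ carries $\alpha$, then}
\begin{align}
|f(t,p_k)|&<\lambda_k^2\theta_ke_k(t),&&0\le t\le t_k,\label{port}\\
|f(t_j,q_j)/c_j-\alpha|&<\tfrac13,&&k_0<j\le k.\label{bit}
\end{align}

Let $\mathcal S_k$ be the set of all solutions with $k$-admissible forcing. It is compact in $C([0,T];\ell^1)$. The property $(H_{k_0})$ holds by the choice of $T$.

\begin{lem}\label{step}
Let $\sqrt\gamma\in\Q$. Assume $(H_k)$ and $\|f_k\|_2\le\|f_{k_0}\|_2+1$. Then there are finitely supported $f_{k+1},\tilde f_{k+1}$ and modes $p_{k+1},q_{k+1}$ such that:
\begin{enumerate}
\item $(H_{k+1})$ holds;
\item the unforced solution with datum $\tilde f_{k+1}$ exists on $[0,T]$ and satisfies \eqref{bit} with $\alpha=1$ for $k_0<j\le k+1$;
\item this solution and all elements of $\mathcal S_{k+1}$ are at distance less than $C2^{-k}$ from $\mathcal S_k$ in $C([0,T];\ell^2)$.
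\end{enumerate}
These conclusions persist, with the same data and modes, in a neighborhood of $\gamma$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_k$ and $m=\lambda^{-190}$. Let $g=iF_k/(2c_{k+1})$. By \eqref{ck}, $\|g\|_{C^1}\le m$. Take the gate of Proposition \ref{Pgate} with $\varepsilon=m\theta_k\min_{[0,T]}e_k$. If $k=k_0$, take the empty gate instead, so that $\Gamma=0$. Consider the coupled system with $p=p_k$, with data $f_k$ and $U_{k+1}(0)$, and with a $(k+1)$-admissible $F$.

\emph{Step 1: existence.} The total $\ell^2$ norm grows by at most $2^{-k}$, so $|v|\lesssim1$. Also $|\Gamma|\lesssim m$. Hence $\|U\|_2\lesssim2^{-k}$, and the forcing
\[
F^\flat=-2i\Gamma w
\]
felt by $f$ is $k$-admissible. By $(H_k)$ and Lemma \ref{tri}, both $f$ and $U$ stay bounded in $\ell^1$. So the solution exists on $[0,T]$, and $f\in\mathcal S_k$. As $F$ varies, these solutions form a compact set.

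\emph{Step 2: the linear response.} Suppose that $F$ carries $\alpha$ at level $k+1$, with the number $\alpha'$. Put
\[
\xi(t)=\int_0^t\Phi_{k+1}(t,s)\big(F(s)\delta_{\qi}\big)\,ds,\qquad\alpha''=\xi(t_{k+1},\qo)/c_{k+1}.
\]
Proposition \ref{Pamp} gives $\|\xi(t)\|_2\lesssim\lambda\theta_{k+1}e_{k+1}(t)$. It also bounds $\partial_s\Phi_{k+1}(t,s)$ by $C\lambda^{3/2}e^{\kappa_{k+1}(t-s)}$ on the invariant subspace. Together with \eqref{carry} and \eqref{ck}, this yields
\[
\alpha''=\frac{\mathsf R_{k+1}(\alpha'\nu_{k+1})}{\mathsf R_{k+1}\nu_{k+1}}+O(\lambda^{-14}).
\]
The quotient is a real-linear function of $\alpha'$ that has norm $1$ and fixes $0$ and $1$. Therefore $|\alpha''-\alpha|\le\frac18+2^{-k}$. Since $\qo\ne\qi$, we have $|\partial_t\xi(t,\qo)|\lesssim\lambda^{1/2}\|\xi(t)\|_2$, and so
\begin{equation}\label{flat}
|\xi(t,\qo)/c_{k+1}-\alpha''|\le\lambda^{-40}\quad\text{for }t_{k+1}-\lambda^{-50}\le t\le t_{k+1}.
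\end{equation}

\emph{Step 3: transmission.} Let $k>k_0$. We claim that $F^\flat$ carries $\alpha$ at level $k$, with the number $\alpha''$. Let $t^\dagger\le t_k$ be maximal such that
\begin{equation}\label{boot}
\int_0^{t^\dagger}\frac{|F^\flat-\alpha''F_k|}{e_k}\,dt\le\lambda^{-20}\theta_k .
\end{equation}
Apply $(H_k)$ to the forcing that equals $F^\flat$ before $t^\dagger$ and $\alpha''F_k$ afterwards. This gives $|v|\le\lambda^2\theta_ke_k$ on $[0,t^\dagger]$. Since $|w|\le1$, Proposition \ref{Pgate} gives
\begin{equation}\label{leak}
|\Gamma-g|\le m\lambda^3\theta_ke_k\quad\text{on }[0,t^\dagger].
\end{equation}
We have $e_k\le1$ on $[0,t_{k+1}]$, and $e_{k+1}\ge1$ on the support of $g$. Hence the reaction on the amplifier is negligible:
\[
\int_0^{\min(t^\dagger,t_{k+1})}\frac{|\Gamma v|}{e_{k+1}}\,dt\lesssim m\lambda^2\theta_k+m\lambda^{5+C_1}\theta_k^2\le\lambda^{-100}\theta_{k+1}.
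\]
Now \eqref{linapp} and \eqref{flat} show that, up to time $\min(t^\dagger,t_{k+1})$,
\begin{equation}\label{outp}
|U(t,\qi)|\lesssim\lambda\theta_{k+1}e_{k+1}(t),\qquad|w(t)/c_{k+1}-\alpha''|\le2\lambda^{-40}\ \text{ if }t\ge t_{k+1}-\lambda^{-50}.
\end{equation}
Because $-2igc_{k+1}=F_k$, we deduce from \eqref{leak} and \eqref{outp} that
\[
|F^\flat-\alpha''F_k|\le2\lambda^{-40}|F_k|+2m\lambda^3\theta_ke_k\quad\text{on }[0,t^\dagger].
\]
After time $t_{k+1}$ we have $g=0$, and only the bound $|w|\le1$ is used. This improves \eqref{boot}, so $t^\dagger=t_k$ and the claim follows. By $(H_k)$, $f$ satisfies \eqref{bit} for $j\le k$. By \eqref{outp}, $|w(t_{k+1})/c_{k+1}-\alpha|<\frac14$. If $k=k_0$, then $\Gamma=0$ and \eqref{outp} follows directly from \eqref{linapp} and \eqref{flat}.

\emph{Step 4: a second datum.} Take $F=0$, and replace $U_{k+1}(0)$ by $U_{k+1}(0)+\xi_0$, where
\[
\xi_0=\int\Phi_{k+1}(0,s)\big(F_{k+1}(s)\delta_{\qi}\big)\,ds\in h^2,\qquad\|\xi_0\|_{h^1}\le\lambda_{k+1}^{C_1}\theta_{k+1}.
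\]
For $t\ge t_{k+2}$, the linear solution $\Phi_{k+1}(t,0)\xi_0$ equals the response $\xi$ to the forcing $F_{k+1}$. So Steps 1--3 apply with $\alpha=1$, apart from the bound on $U(t,\qi)$, which is not needed here. The resulting inequalities are strict, so we may truncate $\xi_0$ to a finite set.

\emph{Step 5: realization.} Apply Proposition \ref{Pglue}. Let $f_{k+1}$ and $\tilde f_{k+1}$ be the images of the two data under $\iota_{L*}$, and let $p_{k+1}=\iota_L(\qi)$ and $q_{k+1}=\iota_L(\qo)$. By compactness, all the strict inequalities above hold with a uniform margin. So they pass to the NLS when $L$ is large, and they persist when $\gamma$ is perturbed. The same is true of (3), since $f\in\mathcal S_k$ and the other components have $\ell^2$ norm $O(2^{-k})$.
\end{proof}

\subsection{Conclusion of the proof}
Let $\sqrt\gamma\in\Q$, and iterate Lemma \ref{step}. By (3) at $t=0$, the data $f_k$ and $\tilde f_k$ converge in $\ell^2$ to a common limit within $C2^{-k_0}$ of $f_{k_0}$. This also provides the bound on $\|f_k\|_2$ required at each step.

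Again by (3), for $K>k$ the unforced solutions with data $f_K$ and $\tilde f_K$ lie within $C2^{-k}$ of the compact set $\mathcal S_k$. So along a subsequence they converge in $C([0,T];\ell^2)$. The forcing $F=0$ carries $0$. Thus at $(t_j,q_j)$ the first limit has modulus at most $|c_j|/3$, while the second has modulus at least $2|c_j|/3$. Returning to the variable $u$ preserves the convergence and these moduli. Since $f_{k_0}$ is arbitrary and $k_0$ can be taken as large as we like, the data obtained are dense.

For irrational tori we play the Banach--Mazur game in the variable $\gamma$, with $f_{k_0}$ and $k_0$ fixed. Given an interval on which $(H_k)$ holds, we pick a point in its interior with rational square root. We apply Lemma \ref{step} there, and answer with a subinterval on which its conclusions persist. The preceding argument works for every $\gamma$ in the intersection of these intervals. By the Banach--Mazur theorem \cite[Chapter 6]{Ox}, it therefore works for a residual set of $\gamma$. It remains to intersect over a countable dense set of data $f_{k_0}$ and over all large $k_0$.\qed

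\begin{rem}\label{sign}
For the sign $-$, the nonlinear terms in all the systems change sign. Proposition \ref{Pamp} then follows by complex conjugation, and the proofs of Propositions \ref{Pgate} and \ref{Pglue} are unchanged. In Lemma \ref{step} one replaces $g$ by $-g$.
\end{rem}

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim}--\ref{secamp} we use the Euclidean inner product on $\Z^2$.

\subsection{Deterministic estimates}
Define
\[
\RR(f_1,f_2,f_3)(p)=\sum_{a\cdot b=0}f_1(p+a)\overline{f_2(p+a+b)}f_3(p+b).
\]
Let $u_j$ be the free solution on the square torus with Fourier coefficients $f_j$. Then $\langle\RR(f_1,f_2,f_3),f_4\rangle$ is the mean of $u_1\bar u_2u_3\bar u_4$ over $[0,2\pi]\times\T^2$. We use the estimate of Herr and Kwak \cite[Theorem 1.1]{HK1}:
\begin{equation}\label{HK}
\|u_j\|_{L^4([0,2\pi]\times\T^2)}\lesssim\big(\log(2+\#\operatorname{supp}f_j)\big)^{1/4}\|f_j\|_2 .
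\end{equation}
For $U$ on $\I^2$ write $U=(V,U')$, where $V$ is the restriction to $\Z^2$. Define the trilinear map $\mathcal B$ by $\mathcal M(U)=\RR(V,V,V)+\mathcal B(U,U,U)$.

\begin{lem}\label{tri}
For $i\in\{1,2,3\}$ and $s\in\{1,2\}$,
\[
\|\RR(f_1,f_2,f_3)\|_2\lesssim\lambda\|f_i\|_2\prod_{j\ne i}\|f_j\|_{h^1},\qquad\|\RR(f_1,f_2,f_3)\|_{h^s}\lesssim\lambda\sum_l\|f_l\|_{h^s}\prod_{j\ne l}\|f_j\|_{h^1}.
\]
The map $\mathcal B$ satisfies the same bounds without the factor $\lambda$. With a bounded forcing at the corners, \eqref{amp} is globally solvable in $h^2\subset\ell^1$.
\end{lem}

\begin{proof}
We may assume that all functions are nonnegative. Pair with $f_4$, and split the two functions measured in $h^1$ into dyadic pieces $\langle p\rangle\sim R_1$ and $\langle p\rangle\sim R_2$. Let $R=\max(R_1,R_2)$. The other two frequencies agree up to a sign and an error $O(RN)$, so we may tile them by squares of side $RN$. H\"older's inequality, \eqref{HK}, and Cauchy--Schwarz over the squares give the constant $\log(RN)/(R_1R_2)$. This sums to $O(\lambda)$.

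Every rectangle satisfies $\langle q_1\rangle^2+\langle q_3\rangle^2=\langle q_2\rangle^2+\langle q\rangle^2$. So the weight can be moved from $q$ to $q_1$ or $q_3$, which gives the second bound. The map $\mathcal B$ consists of $-2\|V\|_2^2V$, diagonal terms, and sums over axis-parallel rectangles. The latter are dominated by products of three matrices, which are bounded in the Hilbert--Schmidt norm.

The same identity shows that \eqref{amp} conserves the $h^1$ norm. With a bounded forcing this norm grows at most linearly, and then the $h^2$ norm grows at most exponentially on bounded intervals.
\end{proof}

\subsection{An unstable stationary wave}
Identify $\R^2$ with $\mathbb C$, and let
\[
\varphi_k(\zeta)=\zeta^ke^{-|\zeta|^2/2},\qquad G_k(p)=N^{-1}\varphi_k(p/N).
\]
The next lemma is a special case of computations in \cite{FGH,GHT}. We include a proof in order to fix the constants. Here $\phi$ is Euler's function, so that $\gcd(a)=\sum_{d\mid a}\phi(d)$ for $a\ne0$.

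\begin{lem}\label{CR}
For fixed $k,l,m$ with $l\le k+m$,
\[
\lambda^{-1}\RR(G_k,G_l,G_m)=\frac{(k+m)!}{2^{k+m}(k+m-l)!}\,G_{k+m-l}+O_{h^1}(\lambda^{-1}).
\]
\end{lem}

\begin{proof}
Let $\zeta=p/N$. All the errors below carry a factor $(1+|\zeta|)^{-10}$, which we omit. The terms with $a=0$ contribute $O(N^{-1})$. For $a\ne0$ we have $b\in\frac{ia}{\gcd(a)}\Z$. The sum over $b$ is thus a Riemann sum, equal to $N^{-3}\big(\gcd(a)\Psi(a/N)+O((1+|a|/N)^{-10})\big)$, where
\[
\Psi(y)=\int_\R\varphi_k(\zeta+y)\overline{\varphi_l(\zeta+y+isy)}\varphi_m(\zeta+isy)\,ds .
\]
The function $\Psi$ decays rapidly, and near $0$ it satisfies $|\Psi|\lesssim|y|^{-1}$ and $|\nabla\Psi|\lesssim|y|^{-2}$. Hence $\sum_{a\ne0}\Psi(da/N)$ equals $(N/d)^2\big(\int\Psi+O((d/N)^{1/2})\big)$ for $d\le N$, and is $O((N/d)^{10})$ for $d>N$. Since $\sum_{d\le N}\phi(d)/d^2=6\pi^{-2}\log N+O(1)$, we obtain
\[
\RR(G_k,G_l,G_m)(p)=N^{-1}\Big(\frac\lambda{\pi^2}\int\Psi+O(1)\Big).
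\]
To compute $\int\Psi$, use the variables $\zeta'=\zeta+y+isy$ and $\vartheta=\arctan s$, for which $dy\,ds=d\zeta'\,d\vartheta$. The other two vertices are $\frac12(\zeta+\zeta')\pm\frac12(\zeta'-\zeta)e^{-2i\vartheta}$. Only the constant term in $e^{-2i\vartheta}$ survives the integration in $\vartheta$. Therefore
\[
\int\Psi=\pi e^{-|\zeta|^2/2}\int\Big(\frac{\zeta+\zeta'}2\Big)^{k+m}\overline{\zeta'}^{\,l}e^{-|\zeta'|^2}d\zeta'=\frac{\pi^2(k+m)!}{2^{k+m}(k+m-l)!}\varphi_{k+m-l}(\zeta).\qedhere
\]
\end{proof}

Let $G=G_3$, which is odd, and let $\omega=15/8$. By Lemma \ref{CR}, $e^{-i\omega\tau}G$ solves $i\partial_\tau V=\lambda^{-1}\RR(V,V,V)$ up to $O_{h^1}(\lambda^{-1})$. In the rotating frame, the linearized operator is the real-linear map
\[
\LL\eta=i\omega\eta-i\lambda^{-1}\big(2\RR(G,G,\eta)+\RR(G,\eta,G)\big).
\]
It is bounded on $\ell^2$ and on $h^1$, uniformly in $N$, and it preserves parity. On the even functions $\eta=xG_0+yG_6$, the equation $\dot\eta=\LL\eta$ reads, up to $O(\lambda^{-1})$,
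\begin{equation}\label{matrix}
i\frac d{d\tau}\begin{pmatrix}x\\ \bar y\end{pmatrix}=\begin{pmatrix}-3/8&45/4\\-1/64&-3/32\end{pmatrix}\begin{pmatrix}x\\ \bar y\end{pmatrix}.
\end{equation}
The eigenvalues of this matrix are $(-15\pm i\sqrt{639})/64$. So \eqref{matrix} has a solution that grows at a rate larger than $0.39$. This is an instance of the instability found in \cite{GGT}.

\section{Counting lemma}\label{count}

We will follow the solution for a time $\tau\sim\log\lambda$. On this scale the errors in Lemma \ref{CR}, which are not smooth functions of $p/N$, can become large. We therefore need to understand $\LL$ on all of $\ell^2$. We start with an elementary lemma of Vinogradov type, in which $\|x\|$ denotes the distance from $x\in\R^2$ to $\Z^2$.

\begin{lem}\label{vino}
Fix $R,\delta>0$, and let $N$ be large. If
\[
\sum_{1\le d\le RN}d^{-1}\big(1+N\|dx\|/d\big)^{-3}>\delta\log N,
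\]
then $\|qx\|\le C_\delta/N$ for some integer $1\le q\le C_\delta$.
\end{lem}

\begin{proof}
For suitable $c,C$ depending on $\delta$, discard the terms with $d\notin[N^c,N^{1-c}]$ or $\|dx\|>Cd/N$. They contribute at most half of the lower bound. So there is $M\in[N^c,2N^{1-c}]$ such that $\gtrsim_\delta M$ integers $d\le M$ satisfy $\|dx\|\le\epsilon:=CM/N$.

Two of these integers differ by some $q\le C_\delta$. Thus $qx\equiv y$ modulo $\Z^2$, with $|y|\le2\epsilon$, and we may assume $y\ne0$. Restricting $d$ to a residue class modulo $q$, we find $x_0$ such that $\|x_0+jy\|\le\epsilon$ for $\gtrsim_\delta M$ integers $j\in[0,M]$. Looking at the larger coordinate of $y$, we see that the number of such $j$ is
\[
\lesssim(1+M|y|)(1+\epsilon/|y|)\lesssim\epsilon/|y|+M\epsilon .
\]
Since $\epsilon\to0$ as $N\to\infty$, this forces $|y|\lesssim_\delta\epsilon/M\lesssim_\delta1/N$.
\end{proof}

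\begin{lem}\label{compact}
For every $\epsilon>0$ there is $n_0$ such that the following holds for large $N$. There are at most $n_0$ orthonormal functions $\psi_i\in\ell^2(\Z)$, each even or odd and supported in $|x|\le n_0N$, and a parity preserving decomposition
\[
\LL=i\omega+\KK'+\KK'',\qquad\KK'=P\KK'P,\qquad\|\KK''\|_{\ell^2\to\ell^2}+\|\KK''\|_{h^1\to h^1}\le\epsilon .
\]
Here $P$ is the orthogonal projection onto the span of the products $\psi_i\otimes\psi_j$.
\end{lem}

\begin{proof}
By Lemma \ref{tri} we may replace $G$ by $N^{-1}g(p/N)$, where $g\in C_c^\infty$ is odd and close to $\varphi_3$. The error goes into $\KK''$. Constants may now depend on $g$. The operator $K=\RR(G,G,\cdot)$ is nonnegative, and its kernel is
\[
K(p,q)=\sum_{r:\,(r-q)\cdot a=0}G(r+a)\overline{G(r)},\qquad a=p-q .
\]
It vanishes unless $|a|\lesssim N$, and $K(p,p)=O(1)$. For $a\ne0$ write $a=\gcd(a)a_0$. Let $\chi$ be the indicator of the square $[-RN,RN]^2$, with $R$ large.

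\emph{Outside the square.} If $|q|\ge RN/2$ and $K(p,q)\ne0$, then $a_0$ lies within an angle $O(1/R)$ of the line $q^\perp$. This sector contains $O(1+M^2/R)$ primitive vectors of length $\sim M$. Each $a_0$ allows $O(N/|a_0|)$ values of $a$, and $O(N/|a_0|)$ values of $r$. Hence $\sum_p|K(p,q)|\lesssim1+\lambda/R$. By Schur's test, $\lambda^{-1}(K-\chi K\chi)$ is small on $\ell^2$ and on $h^1$. The operator $\RR(G,\cdot,G)$ is unchanged by inserting $\chi$ on both sides. Now fix $R$. On the square the two norms are equivalent, so it remains to work in $\ell^2$.

\emph{Reduction to a quadratic form.} We have $\langle K\eta,\eta\rangle=\int|u_G|^2|u_\eta|^2$. By Cauchy--Schwarz, both $|\langle K\eta,\eta'\rangle|$ and $|\langle\RR(G,\eta,G),\eta'\rangle|$ are at most $\langle K\eta,\eta\rangle^{1/2}\langle K\eta',\eta'\rangle^{1/2}$. So it suffices to choose the $\psi_i$, supported in $[-RN,RN]$, such that $\lambda^{-1}\langle K\eta,\eta\rangle$ is as small as we like whenever
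\[
\eta=\chi\eta,\qquad\|\eta\|_2=1,\qquad P\eta=0 .
\]

\emph{Inside the square.} Comparing the sum over $r$ with an integral gives, for $a\ne0$,
\[
K(p,q)=N^{-2}\gcd(a)\Psi(p/N,q/N)+O(N^{-2}),
\]
where $\Psi$ is continuous off the diagonal and $|\Psi(\zeta,\zeta')|\lesssim|\zeta-\zeta'|^{-1}$. The error has operator norm $O(1)$. From $\gcd(a)\le\sum_{d\mid a}d$ we get
\[
\sum_{0<|a|\le3RN}\frac{\gcd(a)}{N^2}\lesssim\lambda,\qquad\sum_{0<|a|\le\delta N}\frac{\gcd(a)}{N|a|}\lesssim\delta\lambda .
\]
By Schur's test we may therefore replace $\Psi$ by a polynomial, with an error $O(\delta\lambda)$.

Let $\rho\in C_c^\infty$ equal $1$ on $[-2R,2R]^2$. Up to $O(1)$, each monomial contributes $\int_{[0,1]^2}\mathfrak m\,\widehat\eta_1\overline{\widehat\eta_2}\,dx$. Here $\eta_1,\eta_2$ are $\eta$ multiplied by monomials in $p/N$, and
\[
\mathfrak m(x)=N^{-2}\sum_{d\le2RN}\phi(d)\sum_{a\in d\Z^2}\rho(a/N)e^{-2\pi ia\cdot x}.
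\]
By Poisson summation, $|\mathfrak m|$ is bounded by a constant times the sum in Lemma \ref{vino}, with $2R$ in place of $R$. So $|\mathfrak m|\lesssim\lambda$ everywhere. Moreover, for any $\delta'>0$, we have $|\mathfrak m|\le\delta'\lambda$ outside the $C_{\delta'}/N$-neighborhood $\mathfrak M$ of the rational points with denominator at most $C_{\delta'}$.

Let the $\psi_i$ span the functions $\mathbf 1_{|x|\le RN}\,e^{2\pi ijx/q}(x/N)^l$ with $q,l\le n_1$. This space is invariant under reflection, so the $\psi_i$ can be taken even or odd. Since $P\eta=0$, Taylor expansion about the rational points gives $|\widehat\eta_i|\le o(1)N$ on $\mathfrak M$, where $o(1)\to0$ as $n_1\to\infty$, uniformly in $N$. As $|\mathfrak M|\lesssim_{\delta'}N^{-2}$, the set $\mathfrak M$ contributes $o(1)\lambda$. Choosing $\delta$, then $\delta'$, then $n_1$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{Pamp}}\label{secamp}

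\subsection{Linear estimates}
The spectrum of a real-linear operator means that of its complexification. Let $\sigma_N$ be the larger of $0$ and the spectral abscissa of $\LL$ on the even functions in $\ell^2$.

\begin{lem}\label{linear}
For every $\epsilon>0$ there is $C_\epsilon$ such that the following holds for large $N$.
\begin{enumerate}
\item On even functions in $\ell^2$, $\|e^{\tau\LL}\|\le C_\epsilon e^{(\sigma_N+\epsilon)\tau}$ for $\tau\ge0$.
\item For every compact interval $J$ there is a linear map $\mathcal D$ on $C(J;h^1_{\rm odd})$, of norm at most $C_\epsilon e^{\epsilon|J|}$, such that $\partial_\tau\mathcal DH=\LL\mathcal DH+H$.
\end{enumerate}
Moreover $\frac13\le\sigma_N\lesssim1$.
\end{lem}

\begin{proof}
We claim that on either space, and for any $\rho_0\ge0$, there is $\rho\in[\rho_0+\epsilon/2,\rho_0+\epsilon]$ such that the resolvent of $\LL$ is bounded by $C_\epsilon$ on the line $\operatorname{Re}z=\rho$.

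Apply Lemma \ref{compact} with $\epsilon/4$. Multiplication by $i\omega$ is skew-adjoint. So the resolvent $R_0(z)$ of $i\omega+\KK''$ is bounded by $12/\epsilon$ for $\operatorname{Re}z>\epsilon/3$. The operator $\KK'$ has bounded rank and norm. Hence $\mathfrak d(z)=\det(1-\KK'R_0(z))$ is holomorphic and uniformly bounded on this half-plane, and tends to $1$ at infinity uniformly in $N$. Furthermore,
\[
\|(z-\LL)^{-1}\|\le C_\epsilon/|\mathfrak d(z)| .
\]
The functions $\mathfrak d(\rho_0+\cdot)$ form a normal family. Any limit tends to $1$ at infinity, so it has only finitely many zeros with $\epsilon/2\le\operatorname{Re}z\le\epsilon$, and some vertical line in this strip avoids them. The claim follows by compactness.

For (1), take $\rho_0=\sigma_N$. Write $e^{\tau\LL}$ as a Cauchy integral over a rectangle of bounded size whose right side lies on this line.

For (2), take $\rho_0=0$ and $J=[0,|J|]$, and extend $H$ by zero. Solve $\dot Y=(\LL-\rho)Y+e^{-\rho\tau}H$ on $\R$ by the Fourier transform. Then $\|Y\|_{L^\infty}\lesssim\|Y\|_{H^1}\le C_\epsilon\sup\|H\|$, and we set $\mathcal DH=e^{\rho\tau}Y$.

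Finally, \eqref{matrix} gives $\|e^{\tau\LL}\|\ge ce^{0.39\tau}-O_\tau(\lambda^{-1})$. Compare this with (1), for $\epsilon=0.01$ and a large fixed $\tau$. This gives $\sigma_N\ge\frac13$.
\end{proof}

\subsection{The reference solution}
We work with the rescaled equation
\begin{equation}\label{resc}
i\partial_\tau U=\lambda^{-1}\mathcal M(U)\qquad\text{on }J=[-2A\log\lambda,A\log\lambda].
\end{equation}
Fix $\epsilon=1/(30A)$, so that $e^{\epsilon|J|}=\lambda^{1/10}$. Let $\psi_1,\dots,\psi_{n'}$ be given by Lemma \ref{compact}. Take $n=2n'$ and $\psi_{n'+i}=\psi_i$. Define $U'_0$ to be zero at the corners, and
\[
U_0'(x,j^*)=\psi_j(x),\qquad U_0'(i^*,y)=\psi_i(y)\qquad(x,y\in\Z).
\]
Then $\|U_0'\|_{h^1}\lesssim1$.

We next introduce a symmetry. Set $-i^*=i^*$. Let $\varsigma=1$ on $\Z$, and let $\varsigma(i^*)$ be $-1$ if $\psi_i$ is even and $+1$ if $\psi_i$ is odd. Define
\[
\Sigma U(x,y)=-\varsigma(x)\varsigma(y)U(-x,-y).
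\]
The four signs on any rectangle have product $1$. So $\Sigma$ is a complex-linear involution that commutes with $\mathcal M$. It fixes $(G,U_0')$.

We look for a solution $U=(e^{-i\omega\tau}(G+\eta),U')$ with $\Sigma U=U$. By Lemmata \ref{tri} and \ref{CR}, the equations have the form
\[
\dot\eta=\LL\eta+H,\qquad\dot U'=H',
\]
where $\|H\|_{h^1}\lesssim\lambda^{-1}+\|\eta\|_{h^1}^2$ and $\|H'\|_{h^1}\lesssim\lambda^{-1}$. Consider the $\Sigma$-invariant functions with
\begin{equation}\label{ball}
\|\eta\|_{h^1}+\|U'-U_0'\|_{h^1}\le\lambda^{-3/4}\quad\text{on }J .
\end{equation}
On this set $H$ and $H'$ have Lipschitz constant $O(\lambda^{-3/4})$. Hence the map $(\eta,U')\mapsto(\mathcal DH,\,U_0'+\int_0^\tau H')$ is a contraction of it into itself. The fixed point is our solution $U$.

Let $\Phi$ be the propagator of \eqref{resc} linearized at $U$, restricted to the invariant subspace $E=\{\xi\in\ell^2:\Sigma\xi=-\xi\}$. Write its solutions as $\xi=(e^{-i\omega\tau}\eta,\xi')$, where now $\eta$ is even. By \eqref{ball},
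\begin{equation}\label{lineq}
\dot\eta=\LL\eta+O(\lambda^{-3/4}\|\xi\|_2),\qquad\dot\xi'=O(\lambda^{-1}\|\xi\|_2).
\end{equation}
Let $\tau_1=A\log\lambda$. Lemma \ref{linear}(1), Duhamel's formula and the spectral radius bound $\|e^{\tau\LL}\|\ge e^{\sigma_N\tau}$ give
\begin{equation}\label{growth}
\|\Phi(\tau,\tau')\|\lesssim\lambda^{1/10}e^{\sigma_N(\tau-\tau')}\quad(\tau'\le\tau),\qquad\|\Phi(\tau_1,0)\|\ge\tfrac12e^{\sigma_N\tau_1}.
\end{equation}

\subsection{The growth is visible at the corners}
Let $Q_1$ be the restriction to the corners $(i^*,j^*)$ with $i,j\le n'$, and $Q_2$ the restriction to those with $i,j>n'$.

\begin{lem}\label{obs}
Let $\xi$ be a solution of the linearized equation in $E$, on an interval $I\subset J$ with endpoint $\tau_0$. For $Q=Q_1$ or $Q_2$,
\[
\max_I\|\xi\|_2\le\lambda\|\xi(\tau_0)\|_2+\lambda^2\max_I|Q\xi| .
\]
\end{lem}

\begin{proof}
We may assume $|I|\ge1$. Let $M=\max_I\|\xi\|_2$ and $M_0=\|\xi(\tau_0)\|_2$. By \eqref{lineq}, $\|\xi'\|_2\le M_0+\lambda^{-3/4}M$. Inserting the decomposition of Lemma \ref{compact} in \eqref{lineq} and applying Gronwall's inequality, we get
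\[
\|\eta\|_2\le\lambda^{1/8}\big(M_0+\max_I\|P\eta\|_2+\lambda^{-3/4}M\big).
\]
At a corner, the linearized equation reads
\[
i\lambda\,\dot\xi(i^*,j^*)=2\sum_{x,y\in\Z}U(i^*,y)\overline{\xi(x,y)}U(x,j^*)+O(\|\xi'\|_2).
\]
By \eqref{ball}, the sum equals $e^{i\omega\tau}\langle\psi_j\otimes\psi_i,\eta\rangle+O(\lambda^{-3/4}M)$. Hence
\[
\|P\eta\|_2\lesssim\lambda|Q\dot\xi|+M_0+\lambda^{-3/4}M .
\]
Only $\lambda^{-1}\mathcal B$ acts at the corners, and we have $\|\dot U\|_{h^1}\lesssim1$ and $\|\dot\xi\|_2\lesssim M$. So $|Q\ddot\xi|\lesssim\lambda^{-1}M$. A difference quotient with step $\lambda^{-1/2}$ then gives
\[
|Q\dot\xi|\lesssim\lambda^{1/2}\max_I|Q\xi|+\lambda^{-3/2}M .
\]
Altogether, $M\lesssim\lambda^{1/8}\big(M_0+\lambda^{3/2}\max_I|Q\xi|+\lambda^{-1/2}M\big)$, and the last term can be absorbed.
\end{proof}

The linearized flow is Hamiltonian, so it conserves $\operatorname{Im}\langle\xi_1,\xi_2\rangle$. Thus the real transpose of $\Phi(\tau,\tau')$ is $-i\Phi(\tau',\tau)i$.

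Put $\Lambda=e^{\sigma_N\tau_1}\ge\lambda^{A/3}$. By \eqref{growth} and Lemma \ref{obs}, there is $\tau_+\in[0,\tau_1]$ with
\[
\|\Phi(0,\tau_+)Q_2\|=\|Q_2\Phi(\tau_+,0)\|\gtrsim\lambda^{-2}\Lambda .
\]
Applying Lemma \ref{obs} backward from $\tau_+$, we find $\tau_-\in[0,\tau_+]$ with
\[
\|Q_2\Phi(\tau_+,\tau_-)Q_1\|=\|Q_1\Phi(\tau_-,\tau_+)Q_2\|\gtrsim\lambda^{-4}\Lambda .
\]
So there are a corner $\qi$ of the first family and a corner $\qo$ of the second for which the corresponding block has norm at least $2\lambda^{-5}\Lambda$. Both $\delta_{\qi}$ and $\delta_{\qo}$ lie in $E$. Since $\Sigma U=U$, it follows that $U$ vanishes at these corners. By \eqref{growth},
\[
\Lambda\ge e^{\sigma_N(\tau_+-\tau_-)}\ge\lambda^{-6}\Lambda\ge\lambda^{300}.
\]

Set $\kappa=\lambda^{1/2}\sigma_N$ and $D=\lambda^{-1/2}(\tau_+-\tau_-)$. Given $t_*$, the function
\[
t\mapsto\lambda^{-1/4}U\big(\tau_++\lambda^{1/2}(t-t_*)\big)
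\]
solves \eqref{amp} on $[0,t_*]$ and satisfies all the required estimates, with room to spare. Finally, truncate its datum to a large finite symmetric set. This preserves the symmetry, and by continuity in $h^1$ it preserves the estimates.\qed

\section{Proof of Propositions \ref{Pgate} and \ref{Pglue}}\label{secglue}

\subsection{Proof of Proposition \ref{Pgate}}
Let $\mathcal A$ be the space of restrictions to $[0,1]$ of absolutely convergent series $\sum c_ne^{2int}$, with the quotient norm. Lipschitz functions on $[0,1]$ belong to $\mathcal A$. For $n\in\Z$ and $\vartheta\in\R$, solve the linear system
\[
i\dot a=2ge^{-2int}b,\qquad i\dot b=2\bar ge^{2int}a,\qquad a(0)=e^{i\vartheta},\quad b(0)=1,
\]
and put $\Psi_{n,\vartheta}=e^{2int}a\bar b$. We have $|a|^2+|b|^2=2$ and $|\partial_t(a\bar b)|\le4m$. So $\|\Psi_{n,\vartheta}-e^{i\vartheta}e^{2int}\|_{\mathcal A}\lesssim m$.

Let $h=\sum c_ne^{2int}$ with $\sum|c_n|\le2\|h\|_{\mathcal A}$. Since $m$ is small,
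\[
\Big\|h-\sum|c_n|\Psi_{n,\arg c_n}\Big\|_{\mathcal A}\le\tfrac12\|h\|_{\mathcal A}.
\]
Iterating from $h=g$, we get $g=\sum_j\mu_j\Psi_{n_j,\vartheta_j}$ with $\mu_j\ge0$ and $\sum\mu_j\lesssim m$.

Truncate this series to a finite sum. Split each term into many equal ones, so that $\max\mu_j$ is as small as we like. Then the linear solutions, multiplied by $\sqrt{\mu_j}$, solve \eqref{gate} with $Z=0$ up to an arbitrarily small error in $\ell^2$. We take their initial values as the data of the gate.

Both the exact and the approximate solution have $\ell^2$ norm $O(\sqrt m)$. On this ball the cubic terms have Lipschitz constant $O(m)$, and the terms containing $Z$ have size $O(\sqrt m|Z|)$. By Gronwall's inequality, the two solutions differ by $O(\sqrt m\int_0^t|Z|)$ plus an arbitrarily small amount. The bound on $\Gamma$ follows.\qed

\subsection{Proof of Proposition \ref{Pglue}}
We first place the points of $\mathcal X$ at vectors whose coordinates are integer polynomials in independent variables $s,\rho_j,X_i,Y_i,z_1,z_2$. The points of $\Z^2$ are placed at themselves.

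Choose a positive integer $M$ with $M/\gamma\in\Z$, and let
\[
d=(1+Ms^2,\ s),\qquad d'=\big(-Ms,\ M(1+Ms^2)/\gamma\big),\qquad d''=(1,\ -Ms/\gamma).
\]
Then $\langle d,d'\rangle_\gamma=0$ and $\langle d,d''\rangle_\gamma=1$. Place $a_j$ at $x_j=p+n_jd''+\rho_jd'$, and $b_j$ at $y_j=x_j+d$. Also put $x_*=p$, $y_*=p+d$ and $n_*=0$.

For $q\in\I^2$, let $\hat q$ be obtained by replacing $i^*$ with $X_i$ in the first coordinate and with $Y_i$ in the second. Write $\sqrt\gamma=k_1/k_2$ with positive integers $k_1,k_2$, and let $\Theta=\operatorname{diag}(k_1,k_2)$. Then $\langle\Theta x,\Theta y\rangle_\gamma=k_1^2\,x\cdot y$. Place $q$ at
\[
y_*+\Theta\big(z(\hat q-\hat q^{\rm out})\big),
\]
where the product with $z=z_1+iz_2$ is complex multiplication. In particular, $\qo$ is placed at $y_*$.

Call a triple $(p_1,p_2,p_3)$ \emph{slow} if the polynomial $\Omega=2\langle p_1-p_2,p_3-p_2\rangle_\gamma$ is constant. We list the slow triples with $p_2\ne p_1,p_3$, up to exchanging $p_1$ and $p_3$.

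\emph{Triples in the amplifier.} Here $\Omega$ is a multiple of $|z|^2$, so it must vanish. In $(\hat q_1-\hat q_2)\cdot(\hat q_3-\hat q_2)$, the two products involve different variables, so each of them is constant. If they are nonzero, then all three points lie in $\Z^2$. If both are zero, then the triple belongs to an axis-parallel rectangle. We obtain exactly the rectangles in \eqref{amp}.

\emph{Triples in $\mathcal X_1=\Z^2\cup\{x_j,y_j\}_j\cup\{y_*\}$.} Note that $\langle d,x-p\rangle_\gamma$ equals $n_l$ at $x=x_l$, and $n_l+\langle d,d\rangle_\gamma$ at $x=y_l$, for all $l$ including $*$. The polynomial $\langle d,d\rangle_\gamma$ has degree $4$. At $x\in\Z^2\setminus\{p\}$, the polynomial $\langle d,x-p\rangle_\gamma$ has degree $1$ or $2$. There are three cases.
\begin{itemize}
\item Suppose that $p_2\in\{x_j,y_j\}$ with $j\ne*$. The coefficient of $\rho_j^2$ vanishes only if $p_1$, say, is the other point of this pair. Then $\langle d,p_3-p_2\rangle_\gamma$ must be constant.
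\item Suppose that $p_2$ involves no $\rho$, but $p_1$ involves $\rho_j$. Then $p_3$ involves no $\rho$, and $\langle d',p_3-p_2\rangle_\gamma=0$. This forces $\{p_2,p_3\}=\{x_*,y_*\}$, and $\langle d,p_1-p_2\rangle_\gamma$ must be constant.
\item Suppose that no $\rho$ appears. If $y_*$ is one of the three points, then $\Omega$ depends on $s$. So the triple lies in $\Z^2$.
\end{itemize}
Apart from the triples in $\Z^2$, we therefore obtain exactly $(y_j,y_l,x_l)$ and $(x_j,x_l,y_l)$, for $j\ne l$ including $*$. Their fourth vertices are $x_j$ and $y_j$, and $\Omega$ equals $2(n_l-n_j)$ and $2(n_j-n_l)$, respectively.

\emph{Mixed triples.} Suppose that the triple meets both $\mathcal X_1\setminus\{y_*\}$ and the amplifier minus $y_*$. In the complex coordinate $x^{(1)}+i\sqrt\gamma\,x^{(2)}$, write $p_i=y_*+u_i+zu_i'$, where $u_i=0$ or $u_i'=0$. The terms of degree two and one in $z$ give
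\[
(u_1'-u_2')\cdot(u_3'-u_2')=0,\qquad\overline{(u_1-u_2)}(u_3'-u_2')+\overline{(u_3-u_2)}(u_1'-u_2')=0 .
\]
If exactly one $u_i'$ is nonzero, then the first equation excludes $i=2$, and the second makes $p_2$ equal to $p_1$ or $p_3$. Otherwise exactly one $u_i$ is nonzero. If $i\ne2$, the second equation again makes $p_2$ equal to $p_1$ or $p_3$. If $i=2$, we get $u_1'=-u_3'\ne0$ and $u_1'\cdot u_3'=0$, which is impossible. So there are no mixed slow triples.

It follows from this list that the coupled system is precisely the Wick ordered equation on $\mathcal X$, with the sum restricted to slow triples. Equivalently,
\[
\dot{\mathbf f}=-i\sum_{\rm slow}e^{it\Omega}\,\mathbf f(p_1)\overline{\mathbf f(p_2)}\mathbf f(p_3)\,\delta_{p_1-p_2+p_3}+2i\|\mathbf f\|_2^2\,\mathbf f+F\delta_{\qi},
\]
where the sum now includes the degenerate triples.

Define $\iota_L$ by giving the variables the values $L,2^L,2^{2^L},\dots$. Every nonconstant polynomial then tends to infinity in absolute value as $L\to\infty$. In particular, $\iota_L$ is eventually injective on each finite set. The function $\iota_{L*}\mathbf f$ satisfies the integral form of \eqref{forced}, with an error bounded in $C_t\ell^1$ by
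\[
\sum_{\text{not slow}}\sup_t\Big|\int_0^te^{it'\Omega(L)}\mathbf f(p_1)\overline{\mathbf f(p_2)}\mathbf f(p_3)\,dt'\Big|+2\sup_t\Big(\big|\|\iota_{L*}\mathbf f\|_2^2-\|\mathbf f\|_2^2\big|\,\|\mathbf f\|_1\Big).
\]
On a compact subset of $C_t\ell^1$, the functions are equicontinuous and have uniformly small tails. So both terms tend to $0$ uniformly, the first by the Riemann--Lebesgue lemma. Since $\|\iota_{L*}\mathbf f\|_1\le\|\mathbf f\|_1$, and since $\mathcal N_\gamma$ is Lipschitz on bounded subsets of $\ell^1$, Gronwall's inequality completes the proof.\qed

\end{document}
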